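\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\bP}{\mathbb P}\newcommand{\bE}{\mathbb E}
\newcommand{\bZ}{\mathbb Z}\newcommand{\bR}{\mathbb R}
\newcommand{\FF}{\mathcal F}\newcommand{\GG}{\mathcal G}
\newcommand{\VV}{\mathcal V}\newcommand{\KK}{\mathcal K}
\newcommand{\JJ}{\mathcal J}\newcommand{\DD}{\mathcal D}
\newcommand{\sD}{\mathsf D}\newcommand{\sS}{\mathsf S}
\newcommand{\sa}{\mathsf a}\newcommand{\sw}{\mathsf w}
\newcommand{\vep}{\varepsilon}
\newcommand{\la}{\langle}\newcommand{\ra}{\rangle}

\begin{document}
\title[Vacant set on thin tori]{Critical time and giant component for the vacant set\\ of random walk on thin tori}
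\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider the sites of $\bZ_N^2\times\bZ_h$ that a simple random walk has not visited after $\theta N^2\log N$ steps, where $h\to\infty$ and $h/\log N\to\alpha\in[0,\infty)$. We prove that they contain a giant component exactly when $\theta<\alpha u_*+\frac3{2\pi}$, with $u_*$ the critical level of random interlacements on $\bZ^3$. We also compute the density of this component.
\end{abstract}
\maketitle

\section{Introduction}
Let $(S_t)$ be the simple random walk on $\bZ_N^2\times\bZ_h$, started uniformly. Its \emph{vacant set} at time $T$ is the complement of $\{S_0,\dots,S_T\}$, and we call the nearest-neighbor components of this set \emph{clusters}. Benjamini and Sznitman \cite{BS} initiated the study of when a giant cluster survives on a torus. For $h=N$ and $T=uN^3$, the vacant set is locally described by the vacant set $\VV^u\subset\bZ^3$ of random interlacements \cite{Sz}, whose law is given by $\bP(A\subset\VV^u)=e^{-u\,{\rm cap}(A)}$. Set
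\[
\eta(u):=\bP(0\text{ lies in an infinite component of }\VV^u),\qquad u_*:=\inf\{u:\eta(u)=0\}.
\]
Then $0<u_*<\infty$ by \cite{Sz,SS}, and the vacant set on the torus has a phase transition at $u=u_*$, see \cite{TW,CT,DGRST}.

We solve the problem for the thin tori that interpolate between dimensions two and three, namely for
\begin{equation}\label{regime}
h=h_N\to\infty,\qquad \frac{h}{\log N}\to\alpha\in[0,\infty),\qquad T=\lfloor\theta N^2\log N\rfloor .
\end{equation}
Let $Z$ be the squared Bessel process of dimension zero, with generator $2z\partial_z^2$, started at $Z_0=2\pi\theta/3$. Put $\kappa:=2\pi\alpha u_*/3$ and, with the convention $0/0=0$,
\begin{equation}\label{vartheta}
\vartheta(\alpha,\theta):=\bE\Big[\eta\Big(\frac{3Z_1}{2\pi\alpha}\Big);\ Z_s<\kappa+1-s\ \text{ for all } s\in[0,1)\Big].
\end{equation}

\begin{theorem}\label{main}
Assume \eqref{regime} with $\theta>0$. The volume of the largest cluster, divided by $N^2h$, converges in probability to $\vartheta(\alpha,\theta)$, which is positive if and only if
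\begin{equation}\label{thetac}
\theta<\theta_c:=\alpha u_*+\frac3{2\pi}.
\end{equation}
With probability tending to one, the number of clusters of diameter at least $N/\log N$ is one if $\theta<\theta_c$ and zero if $\theta>\theta_c$.
\end{theorem}

For $\alpha>0$ the critical number of steps per site is thus $u_*+\frac3{2\pi\alpha}$. It strictly exceeds $u_*$, although the graphs converge locally to $\bZ^3$. For $\alpha=0$ the model is exactly solvable. Stopping the martingale $\exp(-Z_s/(2(1-s)))$ when it first equals $e^{-1/2}$ gives
\[
\vartheta(0,\theta)=\frac{(e^{-\pi\theta/3}-e^{-1/2})_+}{1-e^{-1/2}} .
\]

\subsection{Background and discussion}
The way in which a planar path covers a torus is governed by its excursion counts between concentric circles, whose square roots behave as a Bessel process of dimension zero. This picture gave the first two orders of the cover time \cite{DPRZ,BK} and, in the work of Dembo, Rosen and Zeitouni \cite{DRZ}, its limit law. See \cite{LS,Zh} for the discrete limit laws. Those results concern extreme points, and are reached by following the excursion counts around one or two points at a time. Connectivity of the uncovered set is lost earlier, by a factor of order $\log N$, and requires control of the counts around every point of a random curve.

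When $h=1$, a single loop of the walk disconnects the vacant set, and simulations show no sharp threshold \cite{FK}. See \cite{DEPTV} for excursion clouds in a disc, and \cite{GNQ} for percolation of loop soup occupation fields. The tori of thickness $\alpha\log N$ were used in \cite{DDMP} to interpolate between two and three dimensions for lamplighter chains. We know of no earlier result locating the percolation transition on them. Our proof takes as input the sharpness of the transition of $\VV^u$, from \cite{DGRST} and \cite{GRS}. We do not treat bounded $h$, nor the width of the critical window.

\subsection{High level description of the proof}
Call the square root of the average number of horizontal steps per column in a disc its \emph{level}. As the radius decreases by a factor $e^K$, a level $b$ changes by a Gaussian free field (GFF) increment plus the Bessel drift $-K/(2\pi b)$. Along a level line of the GFF only the drift remains, so $b^2$ loses $\pi^{-1}\log N$ between the scales $N$ and $h$. At scale $h$ the walk is three-dimensional, and the vacant set percolates when $b^2<\frac23u_*h$. Since $b^2\approx\frac23\theta\log N$ at scale $N$, this predicts \eqref{thetac}.

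The difficulty is that the drift is $O(1/b)$ per scale, which is also the size of the non-Gaussian corrections. The isomorphism theorem of \cite{EKMRS} does not separate the two, because its error term is unbounded and depends on the Gaussian field in question. We proceed as follows.

\noindent$\bullet$ {\bf Step I.} We observe the square root of a Brownian occupation density through noise, at increasing resolution. The innovations of this filtering problem form an exact GFF. This is stochastic localization \cite{El,EM}, and is related to the Polchinski coupling of \cite{BH}.

\noindent$\bullet$ {\bf Step II.} An integration by parts along the paths, in the spirit of Stein's method, shows that the drift of the filter is $-1/(2\pi b)+o(1/b)$.

\noindent$\bullet$ {\bf Step III.} An exploration martingale, as in \cite{DL,DW}, provides thick circuits on which the GFF is bounded on one side by $O(b^{0.05})$. Over $K=b^{1.1}$ scales, the drift dominates all errors on such a circuit.

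\noindent$\bullet$ {\bf Step IV.} We iterate this renormalization step down to a scale polynomial in $h$, where we compare with random interlacements.

\subsection{Structure of the paper}
Section~\ref{sec:red} reduces Theorem~\ref{main} to a seed estimate, proved in Section~\ref{sec:seed}, and a renormalization step. Section~\ref{sec:step} derives the latter from a statement on Brownian motion. Steps I, II and III are carried out in Sections~\ref{sec:filter}, \ref{sec:drift} and \ref{sec:gff}, respectively.

\subsection{Notation}
We write $B(z,r)$ for planar discs, $\sD(z,r):=B(z,r)\times\bZ_h$ for cylinders, and $\Lambda(x,l):=x+[-l,l]^3$ for cubes. We fix a smooth radial probability density $\psi$ supported in $B(0,1)$ and set $\psi_r:=r^{-2}\psi(\cdot/r)$. The constants $c,C$ may change from line to line, and $x\lesssim y$ means $x\le(\log b)^Cy$ for large $b$. Standard estimates for Green functions and harmonic functions are used as in \cite{LL}.

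We often use Bernstein's inequality in a Hilbert space \cite{Pi}. If $\xi_1,\dots,\xi_n$ are independent and centered, and $\|\xi_i\|$ has $L^q$ norm at most $Mq$ for every $q\ge1$, then
\begin{equation}\label{bern}
\Big\|\max_{m\le n}\|\xi_1+\dots+\xi_m\|\Big\|_q\le CM(\sqrt{nq}+q),\qquad q\ge2 .
\end{equation}

\section{Proof of Theorem \ref{main}: reduction to two key steps}\label{sec:red}

\subsection{Input on random interlacements}
Say that $V\subset\bZ^3$ is \emph{$l$-regular at $x$} if $V\cap\Lambda(x,0.9l)$ has a component of diameter at least $l/10$, and any two components of $V\cap\Lambda(x,l)$ of diameter at least $l/10$ are connected in $V\cap\Lambda(x,2l)$. With constants depending on $u$,
\begin{align}
\bP\big(0\text{ is connected to }\partial\Lambda(0,l)\text{ in }\VV^u\big)&\le Ce^{-l^c},&&u>u_*,\label{sub}\\
\bP\big(\VV^v\text{ is $l$-regular at $0$ for all }v\in[0,u]\big)&\ge1-Ce^{-l^c},&&u<u_*.\label{super}
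\end{align}
The bound \eqref{sub} and the existence part of \eqref{super} are from \cite{DGRST}. The uniqueness part, simultaneously in $v$, is the strong local uniqueness theorem of \cite{GRS}.

\subsection{Visits, passages and levels}
Let $a\ge h$ be an integer and let $b$ be large. Consider walks started outside $\sD(z,ab^8)$, and their successive excursions from $\partial\sD(z,ab^4)$ to $\partial\sD(z,ab^8)$. If such an excursion enters $\sD(z,2a)$, we call its part between the first and the last time in $\sD(z,2a)$ a \emph{visit}. The \emph{level} of $B(z,a)$ is the square root of the sum of $\psi_a(y-z)$ over the horizontal steps made so far, with $y$ the planar position reached by the step. We write $\beta_n$ for the level after $n$ visits.

Set $l:=\lfloor h^{1/100}\rfloor$ and $\Lambda_x:=\Lambda(x,2l)$. We define \emph{passages} through $\Lambda_x$ in the same way as visits, using the excursions between the spheres of radii $\sqrt h$ and $h/4$ around $x$.

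\begin{lemma}\label{fact}
Condition on the path outside the relevant excursions, on their endpoints, and on which of them contain a visit, or a passage, respectively.

\noindent{\rm(a)} The visits are independent, with densities $1+O(b^{-4}\log b)$ relative to a law $\nu$ that depends only on $a,b,h$.

\noindent{\rm(b)} The passages are independent. Their laws are at most $1+O(l/\sqrt h)$ times the law of an interlacement trajectory that hits $\Lambda_x$, taken between its first and last time there.
\end{lemma}

A site $y\in\bZ^2$ is \emph{open} at a given time if, for every $x\in\{y\}\times\bZ_h$ and every $n$ up to the current number of passages through $\Lambda_x$, the complement of the first $n$ passages is $l$-regular at $x$. The set of open sites decreases in time. Suppose that no passage is in progress above a connected set of open sites. Then all vacant components of diameter at least $l/10$ in the cubes $\Lambda(x,l)$ above that set belong to a single cluster.

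A \emph{circuit of $B(z,a)$} is a circuit of open sites surrounding $z$ in $\{a\le|y-z|\le1.1a\}$. We say that $B(z,a)$ is \emph{blocked} if no vacant path joins $\sD(z,a)$ to the complement of $\sD(z,1.1a)$. For an infinite sequence of visits, set
\begin{align*}
{\rm Bad}^-&:=\{\beta_{\lfloor b^3\rfloor}\le b\}\cup\{\exists n:\ \beta_n\le b,\text{ no circuit after $n$ visits}\},\\
{\rm Bad}^+&:=\{\beta_{\lfloor b^3\rfloor}\le b\}\cup\{\exists n:\ \beta_n\ge b,\text{ not blocked after $n$ visits}\},
\end{align*}
and let $q^\pm(a,b)$ be their probabilities for i.i.d.\ visits of law $\nu$. A finite sequence of visits is always extended by independent samples from $\nu$.

Both events depend only on the first $\lfloor b^3\rfloor$ visits. By Lemma~\ref{fact}, their conditional probabilities for actual walks therefore lie between $q^\pm/2$ and $2q^\pm$. Each visit raises $\beta_n^2$ by at least $c$ with probability at least $c$, so $\bP(\beta_{\lfloor b^3\rfloor}\le b)\le e^{-b}$.

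\subsection{The seed and the renormalization step}

\begin{proposition}\label{seed}
Fix $\delta>0$ and $C_0<\infty$. Let $h$ be large, $h^{20}\le a\le h^{C_0}$ and $h/C_0\le b^2\le C_0h$. For i.i.d.\ visits, the following hold with probability at least $1-b^{-300}$, for all $n$ and all $x\in\sD(z,1.5a)$.

\noindent{\rm(a)} If $\beta_n^2\le C_0h$, then the number of passages through $\Lambda_x$ in the first $n$ visits, divided by ${\rm cap}(\Lambda_x)$, is within $\delta$ of $3\beta_n^2/(2h)$.

\noindent{\rm(b)} If $\beta_n^2\le(1-\delta)\frac23u_*h$, then all sites of $B(z,1.5a)$ are open after $n$ visits.

\noindent{\rm(c)} If $\beta_n^2\ge(1+\delta)\frac23u_*h$, then $B(z,a)$ is blocked after $n$ visits.
\end{proposition}

\begin{proposition}\label{step}
There is $C_1\ge300$ such that the following holds for large $b$ and either sign. Let $a,a'$ be integers with $a'\ge h\vee(b\log a)^{10}$ and $K:=\log(a/a')\in[C_1\log b,b^{1.1}]$. Suppose that
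\[
\pm\Big(b-\frac K{2\pi b}-b'\Big)\in[5b^{0.09},b^{0.2}]\qquad\text{and}\qquad q^\pm(a',b')\le b^{-150}.
\]
Then $q^\pm(a,b)\le b^{-200}$.
\end{proposition}

\begin{corollary}\label{cor}
Fix $\delta\in(0,\frac12)$ and set $b_\pm(a)^2:=(1\pm\delta)(\frac23u_*h+\frac1\pi\log a)$. For large $h$ and all $a\ge h^{20}$, we have $q^\pm(a,b_\pm(a))\le b_\pm(a)^{-200}$.
\end{corollary}

\begin{proof}
We use induction on $a$, writing $b=b_\pm(a)$. Suppose first that $a':=\lceil ae^{-b^{1.1}}\rceil\ge h^{20}$. Treating $\log a\le h$ and $\log a>h$ separately, we see that $a'\ge(b\log a)^{10}$. Also $b-b_\pm(a')=(1\pm\delta+o(1))K/(2\pi b)$, and $K/b\sim b^{0.1}$. So Proposition~\ref{step} applies with $b'=b_\pm(a')$.

Otherwise $\log a=o(h)$ and $b^2=(1\pm\delta+o(1))\frac23u_*h$. If $a\le h^{20}b^{C_1}$, we use Proposition~\ref{seed} with $\delta/2$. If not, we apply Proposition~\ref{step} with $a'=h^{20}$, its hypothesis being supplied by Proposition~\ref{seed}.
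\end{proof}

\subsection{Levels on the torus}
Fix a small $\delta>0$. Set $a_*:=\lfloor N/(\log N)^{10}\rfloor$, and let $a_0:=h^{20}$ if $\alpha>0$ and $a_0:=\lfloor N^\delta\rfloor$ if $\alpha=0$. A disc that has level $\beta$ at time $T$ has \emph{height} $\pi\beta^2/\log N$. For $a=N^{1-s}$, the level $b_\pm(a)$ corresponds to the height $(1\pm\delta)(\kappa+1-s)+o(1)$.

Let $\sw:=\log\log N$ and $r_k:=Ne^{-(k+1)\sw}$. Fix a site $x$, and use the same letter for its planar projection. Let $n_k$ count the excursions from $\partial\sD(x,r_k)$ to $\partial\sD(x,r_{k-1})$ by time $T$. For $k\ge1$ with $r_k\ge a_0$, set $\hat Z_s:=2\sw n_k/\log N$ at $s=k\sw/\log N$, and extend $\hat Z$ as a step function.

\begin{lemma}\label{levels}
{\rm(a)} Any given $O((\log N)^{20})$ discs of radius $a_*$ have heights $Z_0+o(1)$, with probability tending to one.

\noindent{\rm(b)} Consider $O(\log N)$ given discs $B(z,a)$ with $a=N^{1-s}\in[a_0,100a_*]$ and $|z-x|\le2a$. With probability tending to one, each has height $\hat Z_s+o(1)$.

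\noindent{\rm(c)} $\hat Z$ converges in law to $Z$ in the uniform norm. For two sites at planar distance at least $3r_0$, the limits are independent.
\end{lemma}

\begin{proof}
The horizontal steps form a simple random walk on $\bZ_N^2$ of length $(\frac23+o(1))T$, the length being independent of that walk.

(a) Cut the horizontal walk into blocks of $N^2$ steps. By Kac's moment formula, the contribution of a block to $\beta^2$ has $L^q$ norm at most $Cq\sw$, whatever its starting point. The walk mixes, up to parity, in $O(1)$ blocks. Burkholder's inequality then gives $\|\beta^2-\bE\beta^2\|_q\le C_q\sw\sqrt{\log N}$ for each fixed $q$, which suffices.

(b) Let $r_{k+2}\le a\le r_{k+1}$. Given the past, each excursion counted by $n_k$ contributes to $\beta^2$ a variable with mean $\frac2\pi\sw+O(1/\log N)$ and $L^q$ norm at most $Cq\sw$. By the maximal form of Burkholder's inequality, outside an event of probability $(\log N)^{-10}$, the first $n$ excursions contribute $\frac2\pi\sw n+o(\log N)$, uniformly in $n\le(\log N)^{1.1}$. Together with (a) and monotonicity in $n$, this identifies $n_k$ for the bounded $k$ with $r_{k+2}\le a_*\le r_{k+1}$. The proof of (a) applies equally to the radius $r_3$, and gives $2\sw n_1/\log N\to Z_0$. Claim (b) then follows from (c).

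(c) The indices of the successive circles hit by the walk perform a nearest-neighbor walk. At $k\ge1$, its transition probabilities given the past are $\frac12+O((\log N)^{-10})$. We can thus couple the first $(\log N)^3$ transitions with fair coins, independently for two distant sites. So, with probability tending to one, $(n_k)$ lies between two Galton--Watson processes with geometric offspring of mean one and variance two, both started from $(Z_0+o(1))\log N/(2\sw)$. The Feller--Lindvall theorem \cite{Li} concludes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
Note that $\theta<\theta_c$ if and only if $Z_0<\kappa+1$. In that case $Z$ is absorbed at $0$ before reaching the line in \eqref{vartheta} with positive probability, so $\vartheta>0$. Otherwise $\vartheta=0$.

Call $B(z,a)$ \emph{usable} if $S_0,S_T\notin\sD(z,a(\log N)^5)$. The path up to time $T$ then makes a whole number of visits to it. For $a\ge a_0$ we have $b_\pm(a)^2\asymp\log N$. By Corollary~\ref{cor}, we may therefore assume that no event ${\rm Bad}^\pm$ occurs for any of the $O((\log N)^{20})$ usable discs considered below.

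Take discs of radius $a_*$ centered on a square grid of spacing $(1+o(1))a_*$. Outside two regions of diameter $O(N/(\log N)^5)$ they are usable, and every cluster of diameter at least $N/\log N$ crosses the annulus of a usable disc. If $\theta>\theta_c$, then by Lemma~\ref{levels}(a) all usable discs are blocked, so there is no such cluster. If $\theta<\theta_c$, they all have circuits. The circuits of neighboring discs intersect, so they form a connected network of open sites. Hence there is exactly one cluster of diameter at least $N/\log N$.

Clusters of smaller diameter have volume $o(N^2h)$. It thus remains to find the fraction of sites $x$ for which the event $E_x$, that the cluster of $x$ has diameter at least $N/\log N$, occurs.

Suppose that $\alpha>0$. Let $F_x$ be the event that $x$ is connected to $\partial\Lambda(x,l)$ in the vacant set. Up to events of vanishing probability,
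\begin{multline}\label{sandwich}
F_x\cap\{\hat Z_s<(1-2\delta)(\kappa+1-s)\ \forall s\}\\
\subset E_x\subset F_x\cap\{\hat Z_s\le(1+2\delta)(\kappa+1-s)\ \forall s\}.
\end{multline}
For the second inclusion, a violation of the upper bound makes one of the discs $B(x,2^i)$ blocked. For the first, let $a_i:=\lfloor100a_*2^{1-i}\rfloor$, $i\ge1$, as long as this is at least $a_0$. The discs $B(x+(2a_i,0),a_i)$ all have circuits. Consecutive circuits intersect, and the first one meets the network. The last one lies in $B(x,15a_0)$, all of whose sites are open by Proposition~\ref{seed}(b) for $B(x,10a_0)$.

By Proposition~\ref{seed}(a), the number of passages through $\Lambda_x$ is $(3\hat Z_1/(2\pi\alpha)+o(1))\,{\rm cap}(\Lambda_x)$. With probability tending to one, the walk spends fewer than $N$ steps within distance $h$ of $x$, and is outside $\sD(x,r_0)$ during $[T-N,T+N]$. So $\hat Z$ is asymptotically determined by the data conditioned upon in Lemma~\ref{fact}(b). Given these data, the first $O(l)$ passages are within $o(1)$ in total variation of i.i.d.\ interlacement traces. Now $F_x$ is monotone in the number of passages, $\eta$ is monotone and continuous at $0$, and $Z_1$ has no atom other than $0$. Thus, given $\hat Z$, the probability of $F_x$ is asymptotically $\eta(3\hat Z_1/(2\pi\alpha))$.

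Almost surely $Z$ does not touch the line $\kappa+1-s$ without crossing it. The probabilities of both sides of \eqref{sandwich} therefore tend to $\vartheta$, as $N\to\infty$ and then $\delta\to0$.

When $\alpha=0$, we use the upper bound of \eqref{sandwich} for $s\le1-\delta$, without $F_x$. In the lower bound we also restrict to $s\le1-\delta$, and replace $F_x$ by the event that $\sD(x,N^{2\delta})$ is unvisited, so that $x$ is connected to the last circuit. This is the extinction event of the Galton--Watson process, which converges jointly with $\hat Z$ to $\{Z_{1-2\delta}=0\}$. Both probabilities again tend to $\vartheta$.

In either case, the bounding events for two sites at planar distance at least $3r_0$ are asymptotically independent. Chebyshev's inequality completes the proof.\qed

\section{Decoupling and the seed: Proof of Lemma \ref{fact} and Proposition \ref{seed}}\label{sec:seed}

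\begin{proof}[Proof of Lemma \ref{fact}]
Independence follows from the strong Markov property. Let $A:=\sD(z,2a)$, and kill the walk on leaving $\sD(z,ab^8)$. The excursions from $z_1$ to $z_2$ whose visit is a given path $\gamma$, from $y$ to $y'$, have total weight $p_1(y)6^{-|\gamma|}p_2(y')$. Here $p_i(v)$ is the weight of the paths from $v$ to $z_i$ that avoid $A$ after time zero. For $v\notin A$,
\[
p_i(v)=f_i(v)-\bE_v[f_i(\text{entrance point of }A);\ A\text{ is entered}],
\]
with $f_1$ a Green function and $f_2$ a Poisson kernel. Both are positive and harmonic in $\sD(z,ab^4/2)$. Lifting to $\bZ^3$ and using the Harnack inequality and the difference estimate, we find that $f_i$ is constant on $\sD(z,5a)$ up to a factor $1+O(b^{-4})$.

From $\partial\sD(z,4a)$ the walk avoids $A$ with probability at least $c/\log b$. So on this boundary $p_i$ is proportional to the escape probability, up to a factor $1+O(b^{-4}\log b)$. The same then holds on $A$, by decomposing at the hitting time of $\partial\sD(z,4a)$. This proves (a).

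For (b), the same argument applies with escape probabilities bounded below, and gives the error $O(l/\sqrt h)$. The escape probabilities equal the equilibrium measure of $\Lambda_x$ in $\bZ^3$, up to a factor $1+O(l/h)$. Finally, an interlacement trajectory returns to $\Lambda_x$ from distance $h/4$ with probability $O(l/h)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{seed}]
By Lemma~\ref{fact}(a), up to factors $1+o(1)$ we may compute moments under $\nu$ with a walk started on $\partial\sD(z,2a)$ and killed on $\partial\sD(z,ab^8)$. A visit thus raises $\beta_n^2$ by a variable of mean $\mu=\frac2\pi(8+o(1))\log b$ and $L^q$ norm at most $Cq\mu$.

The walk spends an expected time $(\frac32+o(1))\mu$ in each column that meets $\Lambda_x$. By the difference estimate, this time is spread evenly over the $h$ sites of the column. A last exit decomposition then shows that a visit contains on average
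\[
\mu'=(1+o(1))\frac{3\mu}{2h}\,{\rm cap}(\Lambda_x)
\]
passages. After a passage, another one occurs in the same visit with probability $O(l\log h/h)$, so the $q$-th moment of their number is at most $C^qq!\mu'$. As ${\rm cap}(\Lambda_x)\asymp l$, the scalar Bernstein inequality gives (a) for all $n\le Ch/\mu$, with failure probability at most $e^{-h^c}$. With the same probability $\beta_n^2>C_0h$ for larger $n$, if $C$ is large.

The number of trajectories that hit $\Lambda_x$ in the interlacement at level $u$ is Poisson with mean $u\,{\rm cap}(\Lambda_x)$, and is independent of their traces. Take $u=(1-\delta/4)u_*$. By \eqref{super} and Lemma~\ref{fact}(b), the complement of the first $n$ passages is $l$-regular at $x$ for all $n\le(1-\delta/2)u_*{\rm cap}(\Lambda_x)$, except with probability $Ce^{-l^c}$. Likewise, by \eqref{sub}, the first $\lceil(1+\delta/2)u_*{\rm cap}(\Lambda_x)\rceil$ passages separate $x$ from $\partial\Lambda(x,l)$, except with probability $Ce^{-l^c}$. We get (b) and (c) by combining these facts with (a), for a smaller $\delta$ and a larger $C_0$, and summing over the $h^C$ choices of $x$.
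\end{proof}

\section{From Brownian motion to the walk: Proof of Proposition \ref{step}}\label{sec:step}
Let $L$ be the total occupation measure of $\lfloor\pi b^2/(2\log2)\rfloor$ independent planar Brownian motions, started at $(\frac12,0)$ and killed on the unit circle. Set $\sa:=b^{-9}$. On $B(0,3\sa)$ the mean density of $2L$ is $b^2+O(1)$. Let $\beta(z,r):=(2\psi_r*L(z))^{1/2}$. Call $J\subset\vep\bZ^2$ \emph{sparse} if no disc of radius $b^{30}\vep$ contains $b^2$ points of $J$ at mutual distances at least $b^{21}\vep$.

\begin{proposition}\label{brown}
There is $C_2$ such that the following holds for large $b$, for $K:=\log(\sa/\vep)\in[C_2\log b,2b^{1.1}]$ and for either sign, with probability at least $1-e^{-b^{0.05}}$. We have $|\beta(0,\sa)-b|\le b^{0.09}$, and there are a curve $\gamma$ surrounding $0$ in $\{1.02\sa\le|z|\le1.08\sa\}$ and a sparse set $J$ such that
\[
\pm\Big(\beta(z,\vep)-b+\frac K{2\pi b}\Big)\ge-b^{0.09}
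\]
for all $z\in\vep\bZ^2\setminus J$ within distance $b^{30}\vep$ of $\gamma$.
\end{proposition}

\begin{proof}[Proof of Proposition \ref{step}]
Apply Proposition~\ref{brown} with $\hat b:=b\mp2b^{0.09}$ in place of $b$, and dilate space by $n:=a\hat b^9$, taking $\vep=a'/n$. Run the same number of walks on $\bZ^2\times\bZ_h$, killed on leaving $\sD(0,n)$. By \cite{KMT}, we can couple their horizontal parts with the Brownian paths within distance $C(b+\log n)$, except with probability $e^{-b}$. Here two horizontal steps correspond to one unit of Brownian time.

When one member of a coupled pair is killed, the other returns to the central region with probability $O((b+\log n)/n)\le b^{-300}$. By Kac's formula and \eqref{bern}, except with probability $e^{-b}$, every disc of radius $2\vep$ has $L$-mass at most $b^4\vep^2$. As $a'\ge(b\log a)^{10}$, the discrete and the Brownian levels of all discs under consideration then differ by at most one.

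Call the discs $B(z,a')$, $z\in a'\bZ^2\cap B(0,1.1a)$, \emph{cells}. For cells at mutual distances at least $\hat b^{21}a'$, the events ${\rm Bad}^\pm$ with parameters $(a',b')$ are conditionally independent given the path outside their excursions. Each has conditional probability at most $2b^{-150}$. The bad cells thus form a sparse set, except with probability $e^{3K}(Cb^{60}b^{-150})^{\hat b^2}$.

A $*$-connected path of cells that crosses the neighborhood of $\gamma$ contains at least $b^8$ well separated cells, so it cannot lie in the union of two sparse sets. By planar duality, this neighborhood contains a circuit of cells around $0$ which are neither bad nor in $J$.

For the lower sign, these cells have levels at most $b'$, so they have circuits. Neighboring circuits intersect, and their union contains a circuit of $B(0,a)$. The level of $B(0,a)$ already exceeds $b$. By monotonicity, the circuit was present at all times when that level was at most $b$.

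For the upper sign, the cells have levels at least $b'$, so they are blocked. A vacant path across the annulus of $B(0,a)$ would cross the annulus of one of them. So $B(0,a)$ is blocked while its level is still below $b$, and it remains blocked afterwards.

In both cases ${\rm Bad}^\pm$ has probability at most $\frac12b^{-200}$ in this model, and Lemma~\ref{fact}(a) concludes the proof.
\end{proof}

\section{Coupling with the free field: Proof of Proposition \ref{brown}}\label{sec:filter}
From now on
\[
P:=b^{1.11},\qquad\lambda:=b^{-0.02},\qquad w:=k_0:=50\log b,\qquad k_1:=\log(b/\vep)\le3b^{1.1}.
\]

\subsection{The filter}
Let $\Theta(v):=b\,\Theta_1(v/b^2)$. Here $\Theta_1$ is smooth and non-decreasing, vanishes on $(-\infty,\frac1{32}]$, equals $\sqrt v$ on $[\frac1{16},16]$, and is constant on $[32,\infty)$. Fix a smooth radial function $\chi$, supported in the unit disc and equal to one near $0$. For $j,k\in\bR$, let $Q_j$ be the Fourier multiplier with symbol $e^j\chi(e^{-j}\xi)$, and set
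\[
H_j:=e^{\lambda^2e^{-2j}\Delta},\quad\rho_j:=\Theta(2H_jL),\quad\sigma_j:=H_j^{-1}\rho_j,\quad
C_k:=\Big(\int_{-\infty}^kQ_j^2\,dj-\tfrac12\Delta\Big)^{-1}.
\]
We only pair $\sigma_j$ with functions whose frequencies are at most $e^j$, and on these $H_j^{-1}$ is bounded.

Let $W$ be an independent cylindrical Brownian motion on $L^2(\bR^2)$. We observe
\[
dy_j=s_j(L)\,dj+dW_j,\qquad s_j(L):=Q_j\sigma_j ,
\]
and write $\FF_k$ for the $\sigma$-algebra generated by the increments of $y$ up to $k$. Since $|\Theta(v)-\Theta(v')|^2\le C|v-v'|$,
\begin{equation}\label{mass}
\|s_j(L)-s_j(L')\|_2^2\le Ce^{2j}|L-L'|(\bR^2).
\end{equation}
In particular the signal is square integrable. By the innovations theorem \cite{FKK}, $d\bar W_j:=dy_j-\bE[s_j|\FF_j]dj$ defines a cylindrical Brownian motion. Set
\[
m_k:=C_k\int_{-\infty}^kQ_j\,dy_j,\qquad\Xi_k:=\int_{-\infty}^kQ_j\,dW_j,\qquad\Phi_k:=\int_{k_0}^kC_jQ_j\,d\bar W_j .
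\]
As $\partial_kC_k=-C_k^2Q_k^2$, we have $dm_k=C_kQ_k^2\,\bE[\sigma_k-m_k|\FF_k]\,dk+d\Phi_k$. Equivalently,
\begin{gather}
m_k(x)=m_{k_0}(x)+\Phi_k(x)+\int_{k_0}^ke_j(x)\,dj,\qquad e_k(x):=\bE[\sS_k(x)|\FF_k],\label{sde}\\
\sS_k:=C_k^2Q_k^2\Big(-\tfrac12\Delta\sigma_k-\Xi_k+\int_{-\infty}^kQ_j^2(\sigma_k-\sigma_j)\,dj\Big).\notag
\end{gather}
Since $\int_\bR C_j^2Q_j^2\,dj=(-\frac12\Delta)^{-1}$, the field $\Phi_k$ is a whole-plane GFF restricted to the scales between $e^{-k_0}$ and $e^{-k}$. The following is proved in Section~\ref{sec:gff}.

\begin{proposition}\label{gff}
For large $C_2$ and either sign, with probability at least $1-e^{-b^{0.08}}$ there is a curve $\gamma$ as in Proposition~\ref{brown} such that, for all $x$ within distance $2b^{30}\vep$ of $\gamma$,
\[
\pm\psi_\vep*\Phi_{k_1}(x)\ge-b^{0.06}\qquad\text{and}\qquad\sup_{k_0\le k\le k_1}|\Phi_k(x)|\le b^{0.8}.
\]
\end{proposition}

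\subsection{The local picture}\label{sec:local}
Fix $|x|\le2\sa$ and $k\in[k_0,k_1]$. Center space at $x$ and dilate it by $e^k$, with the corresponding Brownian scaling, so that $k$ becomes $0$. Consider the excursions from $\partial B(0,b^{20}/2)$ to $\partial B(0,b^{20})$. Let $\GG$ be generated by their number $n$, their endpoints $z_i,z_i'$ and the remainder of the paths. Given $\GG$ they are independent, and we denote their occupation measures by $L_i$.

With $G$ and $\mathsf H$ the Green function and the Poisson kernel of $B(0,b^{20})$, set
\[
u_i(y,y'):=G(z_i,y)\frac{\mathsf H(y',z_i')}{\mathsf H(z_i,z_i')},\qquad\beta^2:=2\sum_{i\le n}u_i(0,0)\asymp n .
\]
On $B(0,b^{12})^2$ we have $u_i=u_i(0,0)(1+O(b^{-8}))$. By Kac's formula, the $q$-th moment measure of $L_i$ there is the sum over orderings of $u_i(y_1,y_q)G(y_1,y_2)\cdots G(y_{q-1},y_q)$. Hence, for $g$ supported in $B(0,b^{12})$ and conditionally on $\GG$,
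\begin{equation}\label{kac}
\|\la L_i,|g|\ra\|_q\lesssim q\,(\|g\|_1+b^{-50}\|g\|_\infty).
\end{equation}

Call $\GG$ \emph{tame} if $n\le b^5$ and the rescaled mass of $L-\sum_iL_i$ is at most $e^P$. Each path makes a geometric number of excursions, of mean $O(P)$, so $\GG$ is tame except with probability $e^{-P}$. On the tame event, the tails beyond $B(0,b^{12})$ of a Gaussian kernel of width at most $b^{10}$, centered in $B(0,2b^{11})$, are negligible. We discard them without further mention.

For such a kernel $g$, or for $g=\psi_b$, the bounds \eqref{bern} and \eqref{kac} give $\|(2\la L,g\ra)^{1/2}-\beta\|_q\lesssim\sqrt q$, whatever the value of $\beta$. Consider the signal part of the filter,
\[
M_0:=m_0-C_0\Xi_0=\int_{-\infty}^0C_0Q_j^2H_j^{-1}\rho_j\,dj .
\]
The $j$-th kernel here is a Schwartz function of width $e^{-j}$ and $L^1$ norm at most $Ce^{2j}$, and the total integral of these kernels is one. Since $|\rho_j|\le Cb$, we get on the tame event, for $|y|\le b$,
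\begin{equation}\label{track}
\|M_0(y)-\Theta(\beta^2)\|_q\lesssim\sqrt q .
\end{equation}
Moreover, up to an error of at most one, $M_0(y)$ is a function of $L_1,\dots,L_n$.

Let $y'$ denote the increments of $y$ on $[-w,0]$, let $f$ be the kernel of $C_0^2Q_0^2$, and set
\begin{equation}\label{Sprime}
\Xi:=\int_{-w}^0Q_j\,dW_j,\qquad
\sS':=\la f,-\tfrac12\Delta\sigma_0-\Xi\ra+\int_{-w}^0\la Q_j^2f,\sigma_0-\sigma_j\ra\,dj .
\end{equation}
Call $\GG$ \emph{good} if it is tame and $|\beta-b|\le2b^{0.9}$. The next estimate, proved in Section~\ref{sec:drift}, is the core of the paper.

\begin{proposition}\label{drift}
Conditionally on a good $\GG$, uniformly in $p\in[2,P]$,
\[
\Big\|\bE[\sS'|\GG,y']+\frac1{2\pi b}\Big\|_p\lesssim\frac{\lambda p}b .
\]
\end{proposition}

\subsection{Summing over scales}
\begin{lemma}\label{sum}
For $|x|\le2\sa$, the variable
\[
{\rm Err}(x):=\int_{k_0}^{k_1}{\bf1}_{\{|m_k(x)-b|\le b^{0.9}\}}\Big|e_k(x)+\frac1{2\pi b}\Big|\,dk
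\]
satisfies $\bP({\rm Err}(x)>b^{0.085})\le e^{-20b^{1.1}}$.
\end{lemma}

\begin{proof}
Write the bound of Proposition~\ref{drift} as $\lambda'p/b$, with $\lambda'=\lambda(\log b)^C$. Let $E_k$ be the minimum of $P$ and $(b/\lambda')|\bE[\sS'|\GG,y']+\frac1{2\pi b}|$ if $\GG$ is good, and zero otherwise. Then $\bE[e^{E_k/5}|\GG]\le C$, and the truncation at $P$ is active with probability at most $e^{-cP}$.

For good $\GG$, let $\bP'$ be the conditional law under which the signals at times $j\le-w$ are computed from $L-\sum_iL_i$. Under $\bP'$, these old observations are independent of the excursions and of $y'$. The density $d\bP/d\bP'$ is the Cameron--Martin factor of a shift. By \eqref{mass}, the squared norm of that shift is at most $Ce^{-2w}$ times the total duration of the excursions. This duration is a sum of $O(b^2)$ variables with exponential tails at scale $b^{40}$. So the density and its inverse are within $b^{-20}$ of one in $L^{4P}$. This has two consequences.

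First, $\bE[\sS_k(x)|\GG,\FF_k]-\bE[\sS'|\GG,y']$ has $L^P$ norm at most $b^{-10}$, since the terms dropped in \eqref{Sprime} carry a factor $e^{-w}$. By \eqref{track}, the event that $|m_k(x)-b|\le b^{0.9}$ while $\GG$ is not good has probability at most $e^{-cP}$. As $\|\sS_k(x)\|_2\le Cb$, the integrand of ${\rm Err}(x)$ is at most
\begin{equation}\label{integrand}
\frac{\lambda'}b\big(1+\bE[E_k|\FF_k]\big)+R_k,\qquad\text{where }\ \bE R_k\le e^{-cP}.
\end{equation}

Second, let $V$ be $\FF_{k-w}$-measurable with $1\le V\le e^P$. The density lies in $[\frac12,2]$ except with probability $b^{-P}$, so $\bE[Ve^{E_k/5}]\le C\,\bE V$. By Jensen's inequality, the same holds with $\bE[E_k|\FF_k]$ in place of $E_k$.

Let $Y$ be the sum of $\bE[E_k|\FF_k]$ along an arithmetic progression of step $w$ in $[k_0,k_1]$. Iterating the last bound gives $\bE e^{(Y\wedge P)/5}\le C^{k_1}$. Since $Y\le P^2$, we get $\bE(Y-Cb^{1.1})_+\le e^{-30b^{1.1}}$ for large $C$. Now integrate over the starting point of the progression and use \eqref{integrand}. As $\lambda'wb^{0.1}\lesssim b^{0.08}$, Markov's inequality proves the lemma.
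\end{proof}

\begin{proof}[Proof of Proposition \ref{brown}]
Each of the exceptional events below has probability at most $e^{-b^{0.08}}$. Applying \eqref{bern} to the original paths, at scales polynomial in $1/b$, we get $|\beta(0,\sa)-b|\le b^{0.06}$. Together with \eqref{track} and a union bound over a grid of polynomial size, we also get $|m_{k_0}-b|\le b^{0.06}$ on $B(0,2\sa)$. Gaussian tail bounds give $|m_{k_1}|+|\Phi_{k_1}|\le b^2$ on that disc. They also give $|\psi_\vep*C_{k_1}\Xi_{k_1}|\le1$ there, this field having variance $O(b^{-2})$.

By Lemma~\ref{sum} and Fubini's theorem, the set where ${\rm Err}>b^{0.085}$ has area at most $e^{-15b^{1.1}}\le b^{-3}\vep^2$. Let $\gamma$ be as in Proposition~\ref{gff}, and let $x$ be near $\gamma$ and outside that set. By \eqref{sde} and continuity, $|m_k(x)-b|$ never reaches $b^{0.9}$, so the indicator in ${\rm Err}(x)$ is always one. Averaging \eqref{sde} against $\psi_\vep$, we get for $z$ within distance $b^{30}\vep$ of $\gamma$,
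\[
\pm\Big(\psi_\vep*M_{k_1}(z)-b+\frac K{2\pi b}\Big)\ge-2b^{0.085},\qquad|\psi_\vep*M_{k_1}(z)-b|\le2b^{0.8}.
\]

Let $J$ be the set of $z\in\vep\bZ^2\cap B(0,2\sa)$ with $|\psi_\vep*M_{k_1}(z)-\Theta(\beta(z,\vep)^2)|>b^{0.06}$. We may assume that all the corresponding $\GG$, at scale $k_1$, are tame. By Section~\ref{sec:local}, $\{z\in J\}$ then implies an event of the excursions in $B(z,b^{19}\vep)$ which has conditional probability at most $e^{-b^{0.1}}$. For disjoint discs these events are conditionally independent. So $J$ is sparse, by the union bound of Section~\ref{sec:step}. For $z\notin J$ near $\gamma$, the value $\Theta(\beta(z,\vep)^2)$ lies in $[b/2,2b]$ and hence equals $\beta(z,\vep)$. The proposition follows.
\end{proof}

\section{The drift of the filter: Proof of Proposition \ref{drift}}\label{sec:drift}
We condition throughout on a good $\GG$, so that $n\asymp b^2$. Fix $p\in[2,P]$ and set
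\[
\zeta:=(\sqrt p/b)^{1/3}\le b^{-0.14},\qquad r:=\zeta^{-2}\le b^{2/3},\qquad\lambda_j:=\lambda e^{-j}.
\]
Let $X:=(L-\frac12\beta^2\,dy)/\beta$ and $X_j:=H_jX$. By \eqref{bern} and \eqref{kac},
\begin{equation}\label{lin}
\|\la X,g\ra\|_q\lesssim\sqrt q\,(\|g\|_1+b^{-50}\|g\|_\infty),\qquad q\le b^2 .
\end{equation}
Since $2H_jL=\beta^2+2\beta X_j$, Taylor's formula gives, for all values of $X_j$,
\begin{equation}\label{taylor}
\begin{gathered}
\rho_j=\beta+X_j-\frac{X_j^2}{2\beta}+O\Big(\frac{|X_j|^3}{b^2}\Big),\qquad
2\Theta'(2H_jL)=\frac1\beta-\frac{X_j}{\beta^2}+O\Big(\frac{X_j^2}{b^3}\Big),\\
-4\beta^2\Theta''(2H_jL)=\frac1\beta+O\Big(\frac{|X_j|}{b^2}\Big).
\end{gathered}
\end{equation}
The times $j<-10\log b$ carry a factor $e^j\le b^{-10}$ and are negligible wherever \eqref{taylor} is used. A Schwartz function that is paired with $\rho_j$ or with the noise is cut off at $b$ times its width, at a negligible cost. Thus \eqref{lin} applies to all test functions below.

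We show that the second term of $\sS'$ produces the drift, while the first has a negligible conditional mean.

\subsection{The Bessel drift}
\begin{lemma}\label{memory}
$\big\|\int_{-w}^0\la Q_j^2f,\sigma_0-\sigma_j\ra\,dj+\frac1{2\pi b}\big\|_p\lesssim\lambda p/b$.
\end{lemma}

\begin{proof}
By the heat equation and the chain rule,
\[
\partial_t\sigma_t=2\lambda_t^2H_t^{-1}\big(4\beta^2\Theta''(2H_tL)|\nabla X_t|^2\big).
\]
By \eqref{taylor} we may replace the right side by $-2\beta^{-1}\lambda_t^2H_t^{-1}|\nabla X_t|^2$, at a cost $\lesssim p^{3/2}/b^2$. We claim that if $j\le t\le0$, $0\le g\le Ce^{2j}$ and $\int g\le C$, then
\begin{equation}\label{quad}
\Big\|\lambda_t^2\la g,|\nabla X_t|^2\ra-\frac1{4\pi}\int g\Big\|_p\lesssim\lambda p .
\end{equation}
Apply this to the positive and negative parts of $e^{-2j}H_t^{-1}Q_j^2f$. Since $\int Q_j^2f=4e^{2j}$, $\int_{-\infty}^04|j|e^{2j}dj=1$ and $\beta^{-1}=b^{-1}+O(b^{-1.1})$, the lemma follows.

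To prove \eqref{quad}, let $\xi_i\in L^2(g\,dy)$ be the centered version of $\lambda_t\nabla H_tL_i/\beta$. Up to a negligible mean, $\lambda_t\nabla X_t=\sum_i\xi_i$. On $B(0,b^{12})^2$ we have $G(y,y')=\frac1\pi\log(b^{20}/|y-y'|)+O(b^{-16})$. So by Kac's formula, on test functions of integral zero and bounded $L^1$ norm, $X$ has covariance $(-\frac12\Delta)^{-1}$ up to $O(b^{-7})$. This gives $\lambda_t^2\,\bE|\nabla X_t|^2=\frac1{4\pi}+O(b^{-7})$.

The same formula shows that for a unit vector $v\in L^2(g\,dy)$,
\[
\bE\la v,\xi_i\ra^2\le Cb^{-2}\big(\lambda_t^2\|gv\|_2^2+b^{-7}\big)\le C\lambda^2/b^2 .
\]
By \eqref{kac}, $\|\xi_i\|$ has $L^q$ norm $\lesssim q/b$. Now write
\[
\Big\|\sum_i\xi_i\Big\|^2=\sum_i\|\xi_i\|^2+2\sum_i\la\xi_1+\dots+\xi_{i-1},\xi_i\ra .
\]
A sum of $n$ independent centered variables whose $L^q$ norms are at most $q^2$ has $L^p$ norm at most $C(\sqrt{np}+p^2)$, see \cite{HMO}. So the first sum deviates from its mean by $\lesssim\sqrt p/b+p^2/b^2$.

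The second sum is a martingale. By \eqref{bern}, except with probability $e^{-q}$, the partial sums of the $\xi_i$ have norms $\lesssim\sqrt q+q/b$. Stop the martingale when this bound fails, and apply Bernstein's inequality for martingales. Except with probability $3e^{-q}$, the second sum is then $\lesssim(\sqrt q+q/b)(\lambda\sqrt q+\lambda^{-2}q/b)$. Integrating over $q$ yields \eqref{quad}.
\end{proof}

\subsection{Integration by parts along the paths}
Let $\varphi$ be the kernel of $e^{\lambda^2\Delta/2}$. We use the Hilbert norm $\|\mu\|_*:=\|\varphi*\mu\|_2$ on signed measures, and the induced norms on tensor products.

It is convenient to add the observation $\varphi*L/\beta$, corrupted by an independent white noise $W''$. The full observation is then $\bar y=s(L)+W$. Here $s(L):=((s_j(L))_{j\in[-w,0]},\varphi*L/\beta)$, and $W$ now denotes the isonormal process on $L^2([-w,0]\times\bR^2)\oplus L^2(\bR^2)$. Set $\mathcal T\mu:=((Q_j\mu)_j,\varphi*\mu)$, so that $W(\mathcal T\mu)=\la\mu,\bar\Xi\ra$ for $\bar\Xi:=\Xi+\varphi*W''$.

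The derivative of $s$ at $L$ is
\[
\DD\mu=\Big(\big(Q_jH_j^{-1}[2\Theta'(2H_jL)H_j\mu]\big)_j,\ \varphi*\mu/\beta\Big).
\]
Uniformly in $L$, the first two derivatives satisfy
\begin{equation}\label{der}
\|\DD\mu\|\le Cb^{-1}\|\mu\|_*,\qquad\|\DD^2(\mu,\mu')\|\le C\lambda^{-1}b^{-3}\|\mu\|_*\|\mu'\|_* .
\end{equation}
For a non-random $\mu$ supported in $B(0,b^2)$, the bounds \eqref{lin} and \eqref{taylor} also give
\begin{equation}\label{der2}
\big\|\,\|\DD\mu-\mathcal T\mu/\beta\|\,\big\|_{8p}\lesssim b^{-2}\sqrt p\ \|\,|\mu|\,\|_* .
\end{equation}

Let $\diamond$ denote the Wick product with respect to $W$. If $V=\sum_mV_m$ is the chaos expansion of $V$ given the paths, set
\[
[V]:=\Big\|\sum_m(8p)^{m/2}\|V_m\|_{L^2(W)}\Big\|_{4p}.
\]
By hypercontractivity \cite{Ja}, $\|V\|_{2p}\le[V]$ and $\|W(g)\diamond V\|_p\le C\sqrt p\,\|g\|\,[V]$. Call $V$ \emph{null} if $\bE[V|\bar y]=0$.

\begin{lemma}\label{ibp}
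There is a non-random vector-valued measure $\KK_*$ on $B(0,4r)$, with $\|\,|\KK_*|\,\|_*\lesssim1$, such that the following holds with $\KK_*\bar\Xi(x):=\la\KK_*,\bar\Xi(x+\cdot)\ra$. For smooth $v$ supported in $B(0,2b)$, with $\|v\|_1\le C$ and $\|v\|_\infty\le b$, there are null variables $V_1,V_2$ such that
\begin{gather}
\big[\la v,\nabla X-\KK_*\bar\Xi\ra-V_1\big]\lesssim\zeta\sqrt p,\label{first}\\
\Big[\beta\la X,-\tfrac12\Delta v\ra-W(\DD(2vL))+\tfrac12\la v,\KK_*\bar\Xi\diamond\KK_*\bar\Xi\ra-V_2\Big]\lesssim\zeta p.\label{second}
\end{gather}
In \eqref{second} the Wick product is summed over the two coordinates.
\end{lemma}

\begin{proof}
\emph{Step 1: two arms.} For a bounded function $\Psi$, set $F(L):=\bE[\Psi(\bar y)|L]$. By the Cameron--Martin formula,
\begin{equation}\label{cm}
F(L')=\bE\big[\Psi(\bar y)\exp^\diamond W(s(L')-s(L))\,\big|\,L\big].
\end{equation}
In particular $F$ is smooth, with bounded derivatives. Let $\partial_yF$ be its derivative in the direction $\delta_y$.

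Mark a time on the $i$-th excursion according to Lebesgue measure, and let $x$ be the position at that time. The reversed past and the future are two \emph{arms} from $x$, with joint measure $dx\,\mu_x^-\otimes\mu_x^+$. Here $\mu^-_x$ is the Green measure on paths from $x$ to $z_i$, and $\mu^+_x$ is the measure on paths from $x$ that exit at $z_i'$, normalized so that $\mu_y^-\otimes\mu_{y'}^+$ has mass $u_i(y,y')$. In $B(0,b^{12})$, both have the Markov property of Brownian motion.

Let $g[F](y,y')$ be the integral of $F$ when $L_i$ is replaced by the occupation measure of arms from $y$ and $y'$, the other excursions being averaged out. By the Markov property,
\[
-\tfrac12\Delta_yg[F]=g[\partial_yF],\qquad-\tfrac12\Delta_{y'}g[F]=g[\partial_{y'}F].
\]
So $g$ is smooth, by elliptic regularity, and on the diagonal
\begin{equation}\label{diag}
\nabla_x\,g[F](x,x)=(\nabla_y+\nabla_{y'})g[F],\quad
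-\tfrac12\Delta_x\,g[F](x,x)=2g[\partial_xF]-\nabla_y\!\cdot\!\nabla_{y'}g[F].
\end{equation}
Cut off the fundamental solution $-\frac1\pi\log(|y|/r)$ smoothly and radially, between the radii $r$ and $2r$. This gives odd kernels supported in $B(0,2r)$, with $|\KK(y)|\le C/|y|$ and $|\JJ|\le Cr^{-3}$, such that
\begin{equation}\label{grad}
\nabla_yg[F](x,y')=\int\big(\KK(y-x)g[\partial_yF]+\JJ(y-x)g[F]\big)(y,y')\,dy .
\end{equation}

\emph{Step 2: removing an initial piece.} For an arm $\omega$ from $x$, let $\ell_t$ be its occupation measure up to time $t$, and let $d=|\omega_t-x|$. Call $t$ \emph{admissible} if
\[
d\le2r,\qquad t\le d^2,\qquad\sup_{[0,t]}|\omega-x|\le2d,\qquad\|\ell_t\|_*\le d\log b .
\]
For a Brownian bridge of duration $t$ we have $\bE\|\ell_t\|_*^2\le Ct\log(2+t/\lambda^2)$. Considering $t\in[d^2/2,d^2]$, we see that the expected occupation density $\pi(d)$ of a Brownian motion at admissible times is at least $c$, for $0<d\le2r$. Define
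\[
\mathfrak AF:=\int_{\rm adm}\big(\KK(\omega_t-x)\partial_{\omega_t}F+\JJ(\omega_t-x)F\big)(L-\ell_t)\,\frac{dt}{\pi(|\omega_t-x|)} .
\]
By the Markov property, the right side of \eqref{grad} is the integral of $\mathfrak AF$ over arms from $x$ and $y'$.

Write $\mathfrak A_\pm$ for this operator on the two arms. Write $\int v(\cdots)\,dt$ for the integral over all marked times of all excursions, with $v$ evaluated at the marked point. Then \eqref{diag} gives the exact identities
\begin{equation}\label{exact}
\begin{aligned}
\bE[\la v,\nabla L\ra F]&=\bE\int v\,(\mathfrak A_++\mathfrak A_-)F\,dt,\\
\bE[\la L,-\tfrac12\Delta v\ra F]&=\bE\la2vL,\partial F\ra-\bE\int v\,\mathfrak A_+\!\cdot\mathfrak A_-F\,dt .
\end{aligned}
\end{equation}
By \eqref{cm}, each identity takes the form $\bE[\Psi(\bar y)V]=0$, with $V$ not depending on $\Psi$. These are the null variables $\beta V_1$ and $V_2$. The term $\la2vL,\partial F\ra$ corresponds to $W(\DD(2vL))$. It remains to evaluate the terms that contain $\mathfrak A_\pm$.

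\emph{Step 3: the chaos expansion.} We have the deterministic bounds
\begin{equation}\label{weights}
\int_{\rm adm}|\JJ(\omega_t-x)|\,dt\le\frac Cr,\qquad\Big\|\int_{\rm adm}|\KK(\omega_t-x)|\,\delta_{\omega_t}\,dt\Big\|_*\lesssim1 .
\end{equation}
For the second bound, group the times according to $d\in(2^{m-1},2^m]$. In each group $|\KK|\le C2^{-m}$, and the occupation measure has norm at most $\min(2^m\log b,\,C4^m/\lambda)$.

Suppose first that $s$ is replaced in \eqref{cm} by its linearization at $L$. Then $\mathfrak A$ corresponds to $\sum_mI_m(\DD^{\otimes m}\kappa_m)/m!$, where $I_m$ is the multiple Wiener integral and
\[
\kappa_m:=\int_{\rm adm}\big(m\,\KK\,\delta_{\omega_t}\otimes(-\ell_t)^{\otimes(m-1)}+\JJ\,(-\ell_t)^{\otimes m}\big)\frac{dt}{\pi(|\omega_t-x|)} .
\]
The operator $\mathfrak A_+\!\cdot\mathfrak A_-$ corresponds to the Wick product of the two series. By \eqref{weights}, $\|\kappa_m\|_*\lesssim r^{-1}(Cr\log b)^m$. Note that $r\sqrt p/b=\zeta$. So by \eqref{der}, in the norm $[\,\cdot\,]$ each arm contributes a factor $\lesssim r^{-1}=\zeta^2$, and each order of chaos contributes a factor $C\zeta\log b$.

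The integrals $\int v\,\kappa_m^\pm\,dt$ and $\int v\,\kappa_m^+\otimes\kappa_{m'}^-\,dt$ are sums over the independent excursions. By \eqref{bern} and \eqref{kac}, they differ from their means by $\lesssim b\sqrt p$ times the deterministic bound on the kernel. Summing over the orders, the fluctuations contribute $\lesssim b\sqrt p\,\zeta^2$ for one arm, and $\lesssim b\sqrt p\,\zeta^4=p\zeta$ for two arms.

Up to a factor $1+O(b^{-8})$ in the underlying measure, the means are those of independent Brownian arms from a point of intensity $\frac12\beta^2dx$. Since $\JJ$ is odd, $\bE\kappa_0=0$. Define $\KK_*:=\bE\kappa_1$ for an arm from $0$.

For one arm, the orders $m\ge2$ contribute $\lesssim b^2\zeta^4=b\sqrt p\,\zeta$. By \eqref{der2}, the order one, summed over the two arms, gives $\beta\la v,\KK_*\bar\Xi\ra$ up to an error $\lesssim p$. For two arms, the means vanish unless $m,m'\ge1$. The orders $m+m'\ge3$ contribute $\lesssim b^2\zeta^7=p\zeta$. The term $m=m'=1$ gives $\frac12\la v,\KK_*\bar\Xi\diamond\KK_*\bar\Xi\ra$, up to an error $\lesssim p\zeta^3$.

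\emph{Step 4: the linearization error.} By \eqref{der}, linearizing changes a factor $\DD\ell$ by at most $C\lambda^{-1}rb^{-2}\log b$ times our bound on that factor. It changes the multiplier $\Theta'$ in a factor $\DD\delta_y$ by the same relative amount, pointwise. The bound \eqref{weights} still applies to such modified factors. Indeed, if $|u_t|\le H_j\delta_{\omega_t}$ and $\|v_t\|\le1$, then expanding the square shows that $\|\int u_t\otimes v_t\,\nu(dt)\|\le\|\int\delta_{\omega_t}\nu(dt)\|_*$ for any positive measure $\nu$. The same holds for two such factors.

Without using any cancellation, the terms of positive order have total size $\lesssim b^2\zeta^3$ for one arm and $\lesssim b^2\zeta^5$ for two arms. The resulting errors are $\lesssim\lambda^{-1}\zeta$. Linearizing also omits the term $W(\DD^2(\delta_y,\delta_{y'}))$ in $\partial_y\partial_{y'}F$. By \eqref{der} and \eqref{weights}, it contributes $\lesssim\lambda^{-1}\sqrt p/b$. For two arms the total error is in fact $\lesssim\lambda^{-1}\zeta^3\le\zeta$. Collecting the bounds, and dividing the first identity in \eqref{exact} by $\beta$, proves the lemma.
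\end{proof}

\subsection{Cancellation of the quadratic terms}
For $|x|\le b$, set
\[
R_1(x):=\nabla X_0(x)-H_0\KK_*\Xi(x),\qquad R_2(x):=-\tfrac12\Delta X_0(x)-H_0\Xi(x).
\]
Write $V\equiv V'$ if $\bE[V-V'|y']$ is within $\lesssim\lambda p$ of a constant, in $L^p$.

\begin{lemma}\label{prod}
Let $R$ be a coordinate of $R_1(x)$ or $R_2(x)$. Let $U$ be $X_0(x)$, or a coordinate of $\nabla X_0(x)$ or of $H_0\KK_*\Xi(x)$. Then $RU\equiv0$.
\end{lemma}

\begin{proof}
The noise $W''$ is independent of $(U,y')$, so we may replace $\Xi$ by $\bar\Xi$ in $R$. Apply Lemma~\ref{ibp} with $v=H_0\delta_x$. Writing $2vL=\beta^2v+2\beta vX$, we get from \eqref{lin}, \eqref{der} and \eqref{der2} that $[W(\DD(2vL))-\beta\la v,\bar\Xi\ra]\lesssim\lambda^{-1}p$. The Wick square in \eqref{second} has norm $\lesssim p$. So, dividing \eqref{second} by $\beta$, we have in both cases $R=V+E$, with $V$ null and $[E]\lesssim\zeta\sqrt p$.

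Let $U=W(g)$ with $g$ non-random. The first chaos of $R$ has a non-random kernel, so $UR-U\diamond R$ is a constant. The variable $U\diamond V$ is null, since $\bE[\Psi(\bar y)\,W(g)\diamond V]=\bE[\partial_g\Psi(\bar y)V]=0$ for smooth $\Psi$. Finally, $\|U\diamond E\|_p\lesssim\|g\|\zeta p$. Since $\zeta\le\lambda^3$, this shows that $RU\equiv0$ whenever $\|g\|\lesssim\lambda^{-2}$. This covers $H_0\KK_*\Xi(x)$.

The remaining choices have the form $U=\la X,\varphi*g\ra$ with $\|g\|_2\le C\lambda^{-2}$. Then $U+W''(g)$ is a function of $\bar y$, with $L^{2p}$ norm $\lesssim\lambda^{-2}\sqrt p$. Its product with $V$ is null, and its product with $E$ has $L^p$ norm $\lesssim\lambda^{-2}\zeta p$. The term $W''(g)R$ was treated in the preceding paragraph.
\end{proof}

\begin{proof}[Proof of Proposition \ref{drift}]
By Lemma~\ref{memory}, it suffices to show that $\sS'':=\beta\la f,-\frac12\Delta\sigma_0-\Xi\ra$ satisfies $\|\bE[\sS''|y']\|_p\lesssim\lambda p$. Let $\tilde f$ be $H_0^{-1}f$, cut off smoothly within $B(0,b)$, and replace $f$ by $H_0\tilde f$. By \eqref{taylor}, up to an error $\lesssim p^{3/2}/b$ in $L^p$,
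\begin{equation}\label{expand}
\sS''=\beta\la X,-\tfrac12\Delta f\ra-\beta\la f,\Xi\ra+\tfrac14\la\Delta\tilde f,X_0^2\ra .
\end{equation}
By Kac's formula, the mean density of $X$ and the function $\bE X_0^2$ are constant on $B(0,2b)$, up to $O(b^{-7})$. So \eqref{expand} at $p=2$ gives $|\bE\sS''|\lesssim1/b$. It thus suffices to prove that $\sS''\equiv0$.

We first expand $\DD(2fL)$. By \eqref{taylor}, its $j$-th component is
\[
\beta Q_jf+Q_j\big(2fX-H_j^{-1}(X_jH_jf)\big),
\]
up to an error of norm $\lesssim e^jp/b$. Compare the second term with $Q_jH_0(\tilde fX_0)$. Both would equal $Q_j(fX)$ if all heat operators were removed. Let $Q_j^z$ be the kernel of $Q_j$ centered at $z$. The difference at $z$ is $\la X,g_{j,z}\ra$, where
\[
g_{j,z}=2fQ_j^z-H_j\big(H_jf\cdot H_j^{-1}Q_j^z\big)-H_0\big(\tilde f\cdot H_0Q_j^z\big).
\]
Each heat operator has a relative effect $O(\lambda_j^2)$ here, so $\|g_{j,z}\|_1\le C\lambda_j^2e^{3j}(1+e^j|z|)^{-3}$. The $L^2(dz)$ norm of this bound is $O(\lambda^2)$. The part of $W(\DD(2fL))$ that involves $W''$ has mean zero given $y'$. Hence, by \eqref{lin},
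\[
W(\DD(2fL))\equiv\beta\la f,\Xi\ra+\la\tilde fX_0,H_0\Xi\ra .
\]

Next, $\KK_*\Xi$ has frequencies at most one and variance $\lesssim1$, while $\|f-\tilde f\|_1=O(\lambda^2)$. Averaging over $W''$, we get
\[
\la f,\KK_*\bar\Xi\diamond\KK_*\bar\Xi\ra\equiv\la\tilde f,|H_0\KK_*\Xi|^2\ra .
\]
Insert the last two displays in \eqref{second} with $v=f$, and substitute the result in \eqref{expand}. Since $\frac14\Delta(X_0^2)=\frac12|\nabla X_0|^2+\frac12X_0\Delta X_0$, we obtain
\begin{align*}
\sS''&\equiv\la\tilde fX_0,H_0\Xi+\tfrac12\Delta X_0\ra+\tfrac12\la\tilde f,|\nabla X_0|^2-|H_0\KK_*\Xi|^2\ra\\
&=-\la\tilde f,X_0R_2\ra+\tfrac12\la\tilde f,R_1\cdot(\nabla X_0+H_0\KK_*\Xi)\ra .
\end{align*}
The right side is $\equiv0$, by Lemma~\ref{prod} and Minkowski's inequality.
\end{proof}

\section{Thick circuits for the free field: Proof of Proposition \ref{gff}}\label{sec:gff}
Let $\Gamma:=\int_\bR C_jQ_j\,d\bar W_j$, where for $j<k_0$ we subtract the value of the integrand at the origin. This is a whole-plane GFF, with covariance $\frac1\pi\log\frac1{|x-y|}$ modulo constants. Write $\Gamma_\vep:=\psi_\vep*\Gamma$, and let $\Gamma(z,R)$ be the average of $\Gamma$ on $\partial B(z,R)$. Set $\varrho:=b^{30}\vep$ and $t_0:=b^{0.05}$, and tile the plane by squares of side $\varrho$. We let $D:=b^{C_3}$ for a large constant $C_3$, and then take $C_2$ much larger than $C_3$.

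Call $y$ \emph{rough} if the oscillation of $\Gamma_\vep$ on $B(y,10\varrho)$ exceeds $t_0$. Let $\mathcal E$ be the event that the following hold throughout $B(0,2\sa)$, for all $k\in[k_0,k_1]$.
\begin{itemize}
\item[(i)] $|\Gamma_\vep-\psi_\vep*\Phi_{k_1}|\le t_0$, $\ |\Gamma(\cdot,\sa/100)|\le t_0$, $\ |\Gamma_\vep|+|\Phi_k|\le b^2$ and $|\nabla\Gamma_\vep|\le b/\vep$.
\item[(ii)] $|\Phi_k(x)-\Gamma(z,2e^{-\lfloor k\rfloor})|\le b^{0.6}$ if $|x-z|\le e^{-k}$. Also, $|\Phi_k(x)-\Gamma_\vep(z)|\le b^{0.6}$ if $|x-z|\vee e^{-k}\le D^2\varrho$.
\item[(iii)] No disc of radius $D\varrho$ contains $P$ rough points at mutual distances at least $100\varrho$.
\end{itemize}

We have $\bP(\mathcal E)\ge1-e^{-b^{0.09}}$. Indeed, (i) and (ii) follow from the Borell--TIS inequality and a union bound. In the first bound of (i), the scales $j<k_0$ give a field of variance $O(\log b)$ with polynomial correlation length, and the scales $j>k_1$ give variance $O(b^{-2})$. The differences in (ii) have variance $O(\log b)$, and $b^{1.2}/\log b\gg k_1$.

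If (iii) fails while (i) holds, then there are $\lceil P\rceil$ increments of $\Gamma_\vep$ that exceed $t_0/2$, with endpoints on a grid of mesh $\vep/b$. Two such increments at distance $d$ have covariance $O(\varrho^2/d^2)$, so their sum has variance $O(P\log b)$. The probability of this is at most $e^{3k_1}(b^Ce^{-ct_0^2/\log b})^P$.

\begin{lemma}\label{explore}
Let $|z|\le1.1\sa$, $D^2\varrho\le R\le\sa/200$ and $t\ge10t_0$, with $R=\sa/200$ or $R=e^{-\lfloor k\rfloor}$ for some $k\in[k_0,k_1]$. Call a square \emph{low} if $\Gamma_\vep<\Gamma(z,2R)-t$ somewhere within distance $3\varrho$ of it. The probability that $\mathcal E$ holds and a $*$-connected chain of low squares joins $B(z,R/D)$ to $\partial B(z,R)$ is at most $Ce^{-ct^2/\log b}$.
\end{lemma}

\begin{proof}
Start from $A_0:=\bR^2\setminus B(z,R)$. Test one at a time the squares that meet $\partial B(z,R)$, and the neighbors of squares already found to be low. Before each test, add the closed $4\varrho$-neighborhood of the square to the current set. Stop when no square is left to test, or when the set meets $B(z,2R/D)$. This gives connected sets $A_0\subset A_1\subset\cdots\subset A$, which stay at distance at least $R/D$ from $z$. Let $\omega_n$ and $\omega$ be the harmonic measures of $A_n$ and $A$ from $z$.

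The set $A_{n+1}$ is determined by the field on $A_n$, and the potential of $\omega_{n+1}-\omega_n$ vanishes on $A_n$. So $\la\omega_n,\Gamma\ra-\Gamma(z,2R)$ is a martingale with conditionally Gaussian increments. Its total quadratic variation is $\frac1\pi\int\log(2R/|y-z|)\,d\omega\le C\log b$.

Since $\psi$ is radial, the potential of $\psi_\vep*\omega-\omega$ vanishes at the points whose $\vep$-neighborhood lies in $A$. All tests use the field at such points only. Given $A$, the variable $\la\omega,\Gamma_\vep-\Gamma\ra$ is therefore a centered Gaussian. Its variance is at most $C+C\iint\log(2R/|y-y'|)\,d\omega\,d\omega\le C\log b$. Consequently,
\begin{equation}\label{mart}
\bP\big(\la\omega,\Gamma_\vep\ra-\Gamma(z,2R)\le-t/2\big)\le Ce^{-ct^2/\log b}.
\end{equation}

Suppose now that the chain exists and that $\mathcal E$ holds. Then $A$ meets $B(z,2R/D)$, and Beurling's estimate gives $\omega(\{|y-z|\ge R/2\})\le CD^{-1/2}$.

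We claim that the rough points have $\omega$-measure at most $CPD^{-1/2}$. Tile the plane by boxes of side $D\varrho$. By (iii), the rough points of each box are covered by $P+1$ discs of radius $100\varrho$. By Beurling's estimate, a Brownian motion started at distance $D\varrho$ from the box hits $A$ first in a given such disc with probability at most $CD^{-1/2}$. Further, the expected number of boxes meeting $A$ that it approaches within distance $D\varrho$, before hitting $A$, is bounded. This is because after each approach it hits $A$ nearby with probability at least $c$. The claim follows.

Every other point of $\partial A$ lies within distance $10\varrho$ of a point where $\Gamma_\vep<\Gamma(z,2R)-t$. As it is not rough, $\Gamma_\vep\le\Gamma(z,2R)-t+t_0$ there. On $\mathcal E$ we have $|\Gamma_\vep-\Gamma(z,2R)|\le3b^2$ everywhere. So for large $C_3$ the event in \eqref{mart} occurs.
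\end{proof}

\begin{proof}[Proof of Proposition \ref{gff}]
By symmetry we consider the upper sign. Call a square \emph{negative} if $\Gamma_\vep<-20t_0$ somewhere within distance $3\varrho$ of it, and \emph{high} if $\Gamma_\vep>b^{0.7}$ somewhere within that distance. By (ii), a negative square and a high square are never adjacent.

A $*$-connected chain of negative or high squares across $\{1.03\sa\le|z|\le1.07\sa\}$ is thus of a single type. With $R=\sa/200$, it joins $B(z,R/D)$ to $\partial B(z,R)$ for one of $O(D^2)$ grid points $z$. By (i) and Lemma~\ref{explore}, applied to $\Gamma$ and to $-\Gamma$, this has probability at most $e^{-b^{0.09}}$.

If there is no such chain, planar duality provides a circuit of squares that are neither negative nor high. Let $\gamma$ join their centers. By (i), the first bound of the proposition holds.

For the second bound, let $x$ be within distance $2\varrho$ of $\gamma$, and let $z$ be the nearest center on $\gamma$. If $e^{-k}\le D^2\varrho$, then (ii) gives $|\Phi_k(x)|\le2b^{0.7}$. Otherwise, let $R=e^{-\lfloor k\rfloor}$. The circuit joins $B(z,R/D)$ to $\partial B(z,R)$, and $|\Gamma_\vep|\le b^{0.7}$ along it. If $|\Gamma(z,2R)|>2b^{0.7}$, its squares are low with $t=b^{0.7}$, either for $\Gamma$ or for $-\Gamma$. By Lemma~\ref{explore} and a union bound over at most $e^{3k_1}$ pairs $(z,R)$, this happens with probability at most $e^{-b}$. Outside that event, (ii) gives $|\Phi_k(x)|\le3b^{0.7}$.
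\end{proof}

\end{document}
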